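# Tidal friction breaks up almost every system of three or more bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ gravitating bodies, at least one of which is a nonlinear viscoelastic solid. We use the full equations of continuum mechanics in the regime of stiff bodies. Every motion collides, disperses, or converges to a single rigid rotation of the whole system. For $N\ge3$ the last alternative has measure zero, so one dissipative body makes almost every motion collide or disperse. We also classify the final motions of three bodies. No well-posedness, compactness or nondegeneracy hypothesis is needed.

## 1. Introduction

### 1.1 The problem and previous results

Poincaré [P] argued that tidal friction drives a planetary system towards a state in which it rotates as one solid. The modern expectation is that this happens for pairs, while larger systems collide or shed members. See Scheeres [S] and the recent account of Lazarotto and Ragazzo [LR]. The strongest rigorous results I know in this direction are the following.

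* Haus and Bambusi [HB] treat one viscoelastic satellite of a fixed point mass. They show that the motion is unbounded, hits the planet, or tends to a synchronous orbit. They *assume* local well-posedness, global existence, precompactness of bounded orbits, and that relative equilibria are isolated. Local stability for a spherical satellite is studied in [BH].
* Moeckel [M] proves that a relative equilibrium of $N\ge3$ disjoint rigid bodies never minimizes energy at fixed angular momentum. This static statement does not say whether dissipative motions converge, or how many converge to a given equilibrium.
* Lazarotto and Ragazzo [LR] analyse two-body and homographic motions for point masses with a model friction force.

We prove the dynamical statement for every $N$, starting from the partial differential equations.

### 1.2 The model

Fix $N\ge2$ bodies of masses $m_i$. At least one is viscoelastic, and the others are viscoelastic or point masses. All move freely.

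A viscoelastic body has a smooth bounded connected reference domain $B_i\subset\mathbb R^3$ and a smooth density $\rho_i>0$ on $\overline B_i$, with $\int\rho_ix=0$. Its motion $y_i(t,x)$ satisfies

$$\rho_i\ddot y_i=\operatorname{div}P_i+\rho_i\,g(y_i),\qquad P_i\nu=0\ \text{ on }\partial B_i,\qquad P_i=\nabla y_i\big(2W_i'(\Gamma)+\mathbb D_i(\Gamma)\dot\Gamma\big).\tag{1}$$

Here $\Gamma=\nabla y_i^T\nabla y_i$, and $g$ is the exact Newtonian field of all the matter, with gravitational constant $G>0$. The stored energy $W_i$ and the symmetric viscosity tensor $\mathbb D_i$ are real analytic near $\Gamma=I$. We assume $W_i(I)=0$, $W_i'(I)=0$, $W_i''(I)>0$ and $\mathbb D_i(I)>0$. This is the frame-indifferent Kelvin–Voigt law, and it includes the Navier–Stokes viscosity envisaged in [HB].

Write

$$y_i=X_i+R_i(x+u_i),\qquad R_i\in SO(3),\qquad \int\rho_iu_i=0,\quad\int\rho_i\,x\times u_i=0 .\tag{2}$$

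Put $V_i=\dot X_i$ and $v_i=\dot u_i$. Let $s_i$ be the angular momentum of body $i$ about $X_i$, expressed in the frame $R_i$. The state is $z=(q,w)$, with finite-dimensional part $q=(X,V,R,s)$ and elastic part $w=(u,v)$. A point mass has only the variables $X_i,V_i$.

**Contact.** Each body occupies a compact set $K_i(t)$. For a point mass, $K_i$ is a ball of fixed positive radius about $X_i$; gravitationally it may be regarded as a homogeneous ball. For viscoelastic bodies we allow either of two conventions. Let $F_{ij}$ be the force exerted on body $i$ by body $j$.

* **True contact.** $K_i=y_i(\overline B_i)$. Here we assume that each $\overline B_i$ has connected complement, and that $F_{ij}\cdot(X_j-X_i)>0$ whenever two undeformed bodies are placed with disjoint interiors. By Newton's theorem and continuity, this holds for bodies close to spherically symmetric balls.
* **Arbitrary shapes.** $K_i$ is the smallest closed ball centred at $X_i$ that contains the body.

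As in [HB], a motion *collides* if $\inf_t\min_{i\ne j}\operatorname{dist}(K_i,K_j)=0$.

**The regime.** Let $0<\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ depends only on the bodies, and assume $G\le\varepsilon^2$. After rescaling time, this says that the material is sufficiently stiff and viscous; compare [HB, Assumption 2]. Initial data are *admissible* if

* $\|u_0\|_{W^{2,4}}+\|v_0\|_{W^{2,4}}\le\varepsilon$ and $P_i\nu=0$ (for example, $w_0=0$);
* $|V_i|,|s_i|<\varepsilon$ and the $K_i$ are disjoint.

Orbital speeds are of order $\sqrt G$. Nothing is assumed about eccentricities, inclinations, resonances or closeness to an equilibrium. For fixed $w_0$, the admissible $q_0$ form a finite-dimensional open set $Q(w_0)$, with its Lebesgue measure class.

### 1.3 Results

A *cluster* is a set $S$ of bodies that contains a viscoelastic body or consists of a single point mass. Put $d_S=\max_{i,j\in S}|X_i-X_j|$. A *relative equilibrium* of $S$ is a solution $y(t)=e^{t\hat\omega}Y_*$ for $S$ in isolation, with centre of mass at the origin. Here $\hat\omega x=\omega\times x$.

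The cluster *locks* if its state, taken modulo rotations, translations and Galilean boosts, converges to that of one relative equilibrium. Positions converge in $C^1$ and velocities in $H^1$. A pair that locks tends to a circular orbit on which each viscoelastic member always shows the same face to the other.

**Theorem A.** Every admissible datum has a unique solution, which exists as long as the $K_i$ stay apart. If the motion does not collide, exactly one of the following holds.

1. It disperses: $\max_{i,j}|X_i(t)-X_j(t)|\to\infty$.
2. The whole system locks.

**Theorem B.** Fix any admissible $w_0$. If $N\ge3$, then for every $q_0\in Q(w_0)$ outside a meagre set of measure zero, the motion collides or disperses.

More generally, outside such a set, if a non-colliding motion splits into clusters that lock and whose mutual distances tend to infinity, then every cluster has at most two bodies.

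For $N=2$ and suitable $w_0$, a nonempty open set of data locks.

**Theorem C.** Suppose at most one body is a point mass, and the motion does not collide.

1. The limits $\lim X_i(t)/t$ exist. Each class $S$ of bodies with the same limit either locks or satisfies $d_S\to\infty$.
2. If $N=3$, exactly one of the following holds:
   * all three distances tend to infinity;
   * two bodies lock, and the third recedes to distance at least $ct^{2/3}$;
   * all three lock, which happens only on the null set of Theorem B.

For two free bodies, Theorem A gives the trichotomy of [HB] without any of its four assumptions, and strengthens "unbounded" to escape. Its extension to $N\ge3$, and Theorems B and C, are new as far as I know. The conservative three-body problem behaves very differently: it has oscillatory motions and a positive measure of quasi-periodic ones [AKN].

We do not treat large strains or motion after contact. For $N\ge4$ we do not describe the inner structure of a class with $d_S\to\infty$ and $d_S=o(t)$.

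The main difficulty is that friction acts only on strain rates, so the orbits are damped only indirectly. The key step is Lemma 6, which shows that near every rotating relative equilibrium, however degenerate, the strain rates control all relative motion.

## 2. The evolution

### 2.1 Equations in the body frames

Let $\langle\cdot,\cdot\rangle$ be the mass-weighted $L^2$ product. Let $\Pi$ be the orthogonal projection onto fields satisfying the constraints in (2). The spaces of such fields in $L^2$, $H^1$ and $W^{2,4}$ are denoted $\mathcal H,\mathcal V,\mathcal W$. The embedding $\mathcal W\subset C^1$ is compact.

Drop the index $i$. Put $\xi=x+u$, $\hat\Omega=R^T\dot R$ and $\tilde g=R^Tg(y)$, and let $J(u)$ be the inertia tensor of $\xi$. Then

$$R^T\ddot y=R^T\dot V+\dot\Omega\times\xi+\Omega\times(\Omega\times\xi)+2\Omega\times v+\dot v .$$

The test fields $b+\theta\times\xi$ annihilate the stress, and they complement $\mathcal V$ when $u$ is small. Testing (1) with them gives

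$$\dot X=V,\quad m\dot V=R\!\int\!\rho\tilde g,\quad \dot R=R\hat\Omega,\quad \dot s=s\times\Omega+\tau,\tag{3}$$

where $\tau=\int\rho\,\xi\times\tilde g$ and $\Omega=J(u)^{-1}(s-\int\rho\,u\times v)$. Testing with $\mathcal V$ gives

$$M(u)\dot v+A(u)v+\mathcal E'(u)=f(q,w)\quad\text{in }\mathcal V^*.\tag{4}$$

Here $\mathcal E=\sum\int W(\Gamma)$, $A(u)$ is the viscous operator, and

$$M(u)a=a-\Pi\Big[\Big(J^{-1}\!\int\rho\,u\times a\Big)\times u\Big],$$

$$f=\Pi\Big[\tilde g-\Omega\times(\Omega\times\xi)-2\Omega\times v-\big(J^{-1}(s\times\Omega+\tau-J'(u)[v]\Omega)\big)\times u\Big].$$

Let $U$ be the elastic plus gravitational energy, and let $E=\frac12\langle\dot y,\dot y\rangle+U$. Linear and angular momentum are conserved. For $u$ small in $C^1$, Korn's inequality gives

$$\dot E=-D,\qquad D=\langle A(u)v,v\rangle\asymp\|v\|_{\mathcal V}^2 .\tag{5}$$

The operators $A_0=A(0)$ and $H_0=\mathcal E''(0)$ are symmetric and coercive on $\mathcal V$. Let $\mathcal Z\subset\mathcal V^*$ consist of the functionals $\varphi\mapsto\int a\cdot\varphi+\int\Sigma:\nabla\varphi$ with $a\in L^4$ and $\Sigma\in W^{1,4}$, with the quotient norm. We use $L^p$ regularity for coercive elliptic systems with natural boundary conditions [ADN] in the following form: *$A_0$, and $H_0+\lambda A_0$ for $\operatorname{Re}\lambda\ge0$, are isomorphisms $\mathcal W\to\mathcal Z$.*

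Since $W^{1,4}$ is an algebra, $\mathcal E':\mathcal W\to\mathcal Z$ and $A:\mathcal W\to\mathcal L(\mathcal W,\mathcal Z)$ are analytic near $0$. The operator $M(u)-I$ has finite rank and maps $\mathcal V^*$ to $\mathcal W$ with norm $O(\|u\|_{\mathcal W}^2)$.

**Gravity.** For $u$ small in $C^1$, the following bounds hold uniformly up to contact:

$$\|g(y)\|_{L^\infty}\le CG,\qquad \|\delta[g(y)]\|_{L^2}\le CG\|\delta y\|_{H^1}.\tag{6}$$

The first holds because the spatial densities $\mu_j$ are bounded. For the second, the variation of the field $g_j$ of body $j$ on body $i\neq j$ is $\nabla g_j\,\delta y_i$ plus a Calderón–Zygmund transform of $\mu_j\,\delta y_j\circ y_j^{-1}$. Now use $\|\nabla g_j\|_{L^4}\le CG$ and $H^1\subset L^4$. The variation of the self-field is bounded by

$$CG\int|\delta y(x)-\delta y(x')|\,|x-x'|^{-3}\,dx'.$$

Its $L^2$ norm is at most $CG\|\delta y\|_{H^1}$, by Minkowski's inequality. The same bound shows that this derivative depends continuously on $u\in C^1$.

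The self-field is an analytic map of $u\in C^1$ into $L^\infty$, because its kernel remains $O(|x-x'|^{-2})$ for small complex $u$. The mutual fields are analytic while the bodies are apart.

Rewrite (4) as

$$\dot v+A_0v+H_0u=\mathcal N(q,w).$$

When $|s|$, $\|u\|_{\mathcal W}$ and $\|v\|_{\mathcal V}$ are $O(\varepsilon)$, the formulas above give

$$\begin{aligned}\|\mathcal N\|_{\mathcal Z}&\le C\varepsilon^2+C\varepsilon\|v\|_{\mathcal W},\\ \|d\mathcal N\,\delta z\|_{\mathcal V^*}&\le C\varepsilon\big(|\delta q|+\|\delta u\|_{\mathcal V}+\|\delta v\|_{\mathcal V}\big)+C\|v\|_{C^1}\|\delta u\|_{\mathcal V}.\end{aligned}\tag{7}$$

The last term comes from $A'(u)[\delta u]v$.

### 2.2 Existence up to contact

Small-data theory for such materials goes back to Potier-Ferry [PF]. We need bounds that are uniform along arbitrary orbital motion. Define

$$[u]=\sup_t\big(\|u\|_{\mathcal W}+\|v\|_{\mathcal V}+\|\dot v\|_{\mathcal H}\big)+\sup_{|I|\le1}\big(\|v\|_{L^2(I;\mathcal W)}+\|\dot v\|_{L^2(I;\mathcal V)}\big).$$

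We seek solutions with $[u]$ locally finite and $(u,v,\dot v)$ continuous in $\mathcal W\times\mathcal V\times\mathcal H$.

**Proposition 1.** Admissible data have a unique solution, which continues as long as the $K_i$ stay apart. On its whole lifespan,

$$|V|+|s|+[u]\le C\varepsilon .\tag{8}$$

*Proof.* Consider the linear problem $\dot u=v$, $\dot v+A_0v+H_0u=n(t)$, with $a_0:=n(0)-A_0v_0-H_0u_0\in\mathcal H$. Its time derivative is

$$\ddot v+A_0\dot v+H_0v=\dot n,$$

which is solvable by Galerkin's method. For small $\gamma>0$, the functional

$$\|\dot v\|_{\mathcal H}^2+\langle H_0v,v\rangle+\gamma\big(2\langle\dot v,v\rangle+\langle A_0v,v\rangle\big)$$

is equivalent to $\|\dot v\|_{\mathcal H}^2+\|v\|_{\mathcal V}^2$. Its derivative is at most $-c\|\dot v\|_{\mathcal V}^2-c\|v\|_{\mathcal V}^2+C\|\dot n\|_{\mathcal V^*}^2$.

Next, $\dot u+A_0^{-1}H_0u=A_0^{-1}(n-\dot v)$ is an ordinary differential equation in $\mathcal W$. It is exponentially stable, because the bounded operator $A_0^{-1}H_0$ has spectrum in $\operatorname{Re}\lambda>0$. Together these facts give, with $C$ independent of the time interval,

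$$[u]\le C\Big(\|u_0\|_{\mathcal W}+\|v_0\|_{\mathcal V}+\|a_0\|_{\mathcal H}+\sup_{|I|\le1}\big(\|n\|_{L^2(I;\mathcal Z)}+\|\dot n\|_{L^2(I;\mathcal V^*)}\big)\Big).\tag{9}$$

For local existence, take data with $V,s=O(\varepsilon)$ and $(u_0,v_0,a_0)=O(\varepsilon)$ in $\mathcal W\times\mathcal V\times\mathcal H$, where $a_0$ is the value of $\dot v$ given by (4). Admissible data have this property because $P\nu=0$.

Consider the functions with these three initial values and with $[u]\le C'\varepsilon$, for a large constant $C'$. This set is nonempty. It contains the solution of $\dot v+A(u_0)v=a_0+A(u_0)v_0$, whose right side is $O(\varepsilon)$ in $\mathcal Z$ by (4).

Given $u$ in this set, solve (3) for $q$, and then solve the linear problem with $n=\mathcal N(q,w)$. By (7), the terms of (9) involving $n$ are $O(\varepsilon^2)$, so the set is mapped into itself.

On $[0,t_0]$ this map has Lipschitz constant at most $C\varepsilon+C_d\sqrt{t_0}$. The second term comes from the smooth mutual fields, and $C_d$ depends only on a lower bound $d$ for the separation. Every other term is at least quadratic or carries a factor $G$. The highest-order terms of $\dot n$ are $(A(u)-A_0)\dot v$ and $A'(u)[v]v$. They and their differences are controlled by

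$$\|u\|_{L^\infty C^1}\|\dot v\|_{L^2\mathcal V}\quad\text{and}\quad\|v\|_{L^2C^1}\|v\|_{L^\infty\mathcal V}.$$

The contraction principle gives existence and uniqueness for a time depending only on $d$ and $\varepsilon$.

Finally, $E(t)\le E(0)\le C\varepsilon^2$, and $U\ge-CG$ while $u$ is small. Hence $V,s=O(\varepsilon)$. As long as $[u]\le C'\varepsilon$, estimates (7) and (9) give $[u]\le C_0\varepsilon+C(C')\varepsilon^2$, with $C_0$ independent of $C'$ and of the separation. Take $C'=2C_0$. A continuity argument proves (8), and the solution continues until contact. ∎

We take $\varepsilon_0$ small enough that this also applies with $\varepsilon$ replaced by the fixed multiples of it that occur below. We may also assume that, under (8),

$$F_{ij}\cdot(X_j-X_i)>0\quad\text{whenever }K_i\cap K_j=\emptyset .\tag{10}$$

For disjoint balls centred at $X_i$ and $X_j$, the integrand of this expression is positive. Under the true-contact convention, a failure of (10) along a sequence $\varepsilon\to0$ would therefore occur at bounded distance. After division by $G$, a limit placement would contradict the hypothesis on the shapes.

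### 2.3 Differences of solutions

For nearby states, define $\delta=z'-z$ componentwise, with $\delta R=\log(R^TR')$. Use the norms

$$|\delta q|_\varepsilon^2=\varepsilon(|\delta X|^2+|\delta R|^2)+|\delta V|^2+|\delta s|^2,\qquad\|\delta w\|^2=\|\delta u\|_{\mathcal V}^2+\|\delta v\|_{\mathcal H}^2,$$

and $\|\delta\|=\max(|\delta q|_\varepsilon,\|\delta w\|)$. Rotations, translations and boosts act isometrically on differences.

**Lemma 2.** There is an integer $T$, depending only on the bodies, with the following properties for solutions satisfying (8).

(a) Suppose $z$ has no contact on $[0,T]$, and $\|\delta(0)\|$ is small in terms of the least separation of $z$. Then $z'$ has no contact on $[0,T]$, and

$$\sup_{[0,T]}\|\delta\|\le C\|\delta(0)\|,\quad|\delta q(T)-\delta q(0)|_\varepsilon\le\tfrac1{10}\|\delta(0)\|,\quad\|\delta w(T)\|\le\tfrac13\|\delta(0)\|.\tag{11}$$

(b) Partition the bodies into clusters, and let $z_*(t)$ consist of one relative equilibrium for each cluster. Let $\mathcal S(t)$ be the solution operator of the equations linearized at $z_*$, without interaction between clusters. Then $\mathcal S$ satisfies (11), and

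$$\delta(T)=\mathcal S(T)\delta(0)+o(1)\|\delta(0)\|.$$

Here $o(1)\to0$ as $z(0),z'(0)\to z_*(0)$ and the distances between clusters tend to infinity, each cluster being viewed in its own Galilean frame.

*Proof.* The Lyapunov functional above, applied to $(u,v)$, shows that solutions of $\dot v+A_0v+H_0u=0$ decay exponentially in $\mathcal V\times\mathcal H$. Choose $T$ so that the time-$T$ map has norm at most $1/4$.

The difference $\delta$ solves a linear system whose coefficients are derivatives averaged along the segment from $z$ to $z'$. By (3), (6) and (7),

$$|\delta\dot q|_\varepsilon\le C\sqrt\varepsilon\,\|\delta\|,\qquad \|\delta\mathcal N\|_{\mathcal V^*}\le C\big(\sqrt\varepsilon+\|v\|_{C^1}+\|v'\|_{C^1}\big)\|\delta\|+C\varepsilon\|\delta v\|_{\mathcal V}.$$

The linear energy estimate bounds $\sup\|\delta w\|+\|\delta v\|_{L^2\mathcal V}$ by $C\|\delta w(0)\|+C\|\delta\mathcal N\|_{L^2\mathcal V^*}$. Also $v,v'=O(\varepsilon)$ in $L^2C^1$. So $\delta$ differs by $O(\sqrt\varepsilon)\|\delta(0)\|$ from the solution with $\delta\dot q=0$ and $\delta\mathcal N=0$. This proves (11) as long as the segment avoids contact. By (8), closeness of $u$ and $u'$ in $\mathcal V$ implies closeness in $C^1$, so a continuity argument completes (a).

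In (b), the forces between clusters and their derivatives tend to zero. The same estimate gives $z,z'\to z_*$ on $[0,T]$ and $v,v'\to0$ in $L^2\mathcal V$. Interpolation with (8) gives $u,u'\to u_*$ uniformly in $C^1$, and $v,v'\to0$ in $L^2C^1$. Thus the coefficients of the linear system converge in operator norm to those at $z_*$. The convergence is uniform in time for the coefficients of $\delta v$, and in $L^2(0,T)$ for the others. The energy estimate then gives (b). ∎

## 3. Motions without dissipation

From now on, constants may depend on $G$ and on the motion or equilibrium considered. For a non-colliding motion, (5) gives $\int_0^\infty D<\infty$.

Let $S$ be a cluster with a viscoelastic member, labelled $1$. Its *reduced state* is $(r,w)$, where

$$r=\big(R_1^T(X_j-X_1),\ R_1^T(V_j-V_1),\ R_1^TR_j,\ s_j\big)_{j\in S}.$$

Let $\varrho_S(t)$ be the distance from $S$ to the other bodies, with $\varrho_S=\infty$ if there are none.

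The next lemma extends the analytic continuation idea of [HB] by separating the contributions of several sources.

**Lemma 3.** Let the $K_j$ be disjoint, and fix $i$. For $j\ne i$, let $\psi_j$ be harmonic outside $K_j$ and vanish at infinity. If $\sum_{j\ne i}\nabla\psi_j$ equals an affine map on a nonempty open subset of $K_i$, then that map and every $\psi_j$ vanish.

*Proof.* Each $K_j$ has connected complement, so $\bigcup_{j\ne i}K_j$ does too. The identity extends to that complement by analyticity. Decay at infinity forces the affine map and $\sum\psi_j$ to vanish. Then $\psi_j=-\sum_{k\ne i,j}\psi_k$ extends harmonically across $K_j$, and it vanishes by Liouville's theorem. ∎

Suppose $S$ is isolated and $v=0$. In its own frame, a viscoelastic body $i$ carries the load

$$\ell_i=\tilde g_i^{\rm self}-a_i-\mathsf L_i\xi_i-\sum_{j\ne i}\nabla\Phi_{ij}(\xi_i),\qquad a_i=R_i^T\dot V_i,\quad \mathsf L_i=\dot{\hat\Omega}_i+\hat\Omega_i^2 .\tag{12}$$

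Here $\Phi_{ij}$ is the potential of body $j$ in frame $i$. The quantities $a_i,\mathsf L_i$ are the functions of $r$ given by (3) with $u$ frozen. Thus $\ell_i$ is orthogonal to all fields $b+\theta\times\xi_i$, and $f_i=\Pi\ell_i$. For small $u$, the projection $\Pi$ is injective on that orthogonal complement. So at fixed $u$, a variation that leaves $f_i$ unchanged leaves $\ell_i$ unchanged.

**Lemma 4.** Consider a non-colliding motion and times $t_k\to\infty$ with $d_S(t_k)$ bounded and $\varrho_S(t_k)\to\infty$. Along a subsequence, the reduced state converges to that of a relative equilibrium, uniformly on $[t_k,t_k+1]$, with $u$ converging in $C^1$ and $v$ in $\mathcal V$. If $|S|\ge2$, then in every relative equilibrium $\omega\ne0$ and some $X_j$ is off the axis.

*Proof.* By (8) and $\int D<\infty$, along a subsequence $v\to0$ uniformly in $\mathcal V$, $u\to u_*\in\mathcal W$ uniformly in $C^1$, and $r$ converges uniformly. The limit solves the equations of $S$ in isolation, with disjoint $K_j$ and constant $u$. Put its centre of mass at rest at the origin.

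By (4), $f_i$ is constant in time, and hence so is $\ell_i$. Differentiate (12) in time and apply Lemma 3. This gives $\dot{\mathsf L}_i=0$ and $\partial_t\Phi_{ij}=0$.

The symmetric part $\hat\Omega_i^2$ of $\mathsf L_i$ is therefore constant. Hence so are $\Omega_i$ and $\omega_i=R_i\Omega_i$. The dipole term of $\Phi_{ij}$ at infinity shows that each $X_j$ is fixed in frame $i$. So the origin is fixed in that frame too, and

$$X_j(t)=e^{t\hat\omega_i}X_j(0)\quad\text{for all } j \text{ and all viscoelastic } i .$$

If $|S|=1$ we are done. Otherwise (10) gives

$$-\sum m_jX_j\cdot\ddot X_j=\sum_{i<j}F_{ij}\cdot(X_j-X_i)>0 .\tag{13}$$

So some $X_j$ moves on a nontrivial circle. That motion determines $\omega_i$, so all the $\omega_i$ coincide. Inequality (13) also proves the last assertion. ∎

Let $L_S$ be the angular momentum of $S$ about its centre of mass. While $d_S$ is bounded, the external field varies across $S$ by $O(\varrho_S^{-3})$. Hence $\dot L_S=O(\varrho_S^{-3})$.

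**Lemma 5.** Consider a non-colliding motion with $d_S(t_k)\le d_0$ and $t_k\to\infty$. For $d>d_0$, let $I_k=[t_k,t_k')$ be the maximal interval on which $d_S<d$. Suppose that for every such $d$,

$$\inf_{I_k}\varrho_S\to\infty\quad\text{and}\quad\int_{I_k}\varrho_S^{-3}\to0 .$$

Then $d_S$ is bounded.

*Proof.* We first show that a relative equilibrium with large $d_S$ has $|L_S|^2\ge c\,d_S$. The total force on each body is perpendicular to $\omega$, so no plane perpendicular to $\omega$ separates the bodies. Their extent along the axis is therefore bounded, and $I_\perp=\sum m_j|X_j^\perp|^2\ge c\,d_S^2$, where $X_j^\perp$ is the component perpendicular to $\omega$. Keeping only the farthest pair in (13) gives $|\omega|^2I_\perp\ge c/d_S$. Hence $|L_S|^2\ge|\omega|^2I_\perp^2\ge c\,d_S$.

By (8), $|L_S(t_k)|\le L_0$ for some $L_0$. Choose $d>d_0$ larger than the diameter of every relative equilibrium with $|L_S|\le L_0$. If all $t'_k$ were finite, then $|L_S(t_k')|\le L_0+o(1)$. Lemma 4 at the times $t_k'$ would then give such an equilibrium of diameter $d$, a contradiction. ∎

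## 4. Dissipation controls the motion

In this section $E,U,D,L$ refer to $S$ alone, in its centre-of-mass frame. Let $y$ be its centred configuration, and put

$$Y=R_1^Ty,\qquad\Lambda=R_1^TL,\qquad\Omega^\circ=J(u_1)^{-1}s_1 .$$

Let $\mathbb I(Y)$ be the inertia tensor about the centre of mass. Smale's amended potential is

$$\Psi_\Lambda(Y)=U(Y)+\tfrac12\Lambda\cdot\mathbb I(Y)^{-1}\Lambda .$$

With $\bar\Omega=\mathbb I^{-1}\Lambda$ we have

$$\begin{aligned}E&=\Psi_\Lambda(Y)+\tfrac12\min_{\theta\in\mathbb R^3}\|\dot Y-\theta\times Y\|_{L^2}^2,\\ d\Psi_\Lambda(Y)\varphi&=dU(Y)\varphi+\langle\bar\Omega\times(\bar\Omega\times Y),\varphi\rangle .\end{aligned}\tag{14}$$

Write $\|\cdot\|_*$ for the norm dual to $H^1$. Let $b$ be the external gravitational acceleration on $S$ minus its mass average.

Fix a relative equilibrium $(r_*,u_*)$ with $\omega\ne0$ and energy $E_*$. Its configuration $Y_*$ is a critical point of $\Psi_{\Lambda_*}$.

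**Lemma 6.** There are $\eta,C>0$ with the following property. Suppose that (8) holds, and that on a unit interval $I$,

$$|r-r_*|+\|u-u_*\|_{C^1}+\|v\|_{\mathcal V}\le\eta,\qquad \|b\|_{L^\infty}\le\beta\le\eta .$$

Put $\sigma^2=\int_ID+\beta^2$. Then:

1. $\|\dot r\|_{L^2(I)}\le C\sigma$;
2. $|\Omega^\circ\times\mathbb I(Y)\Omega^\circ|\le C\sigma$ throughout $I$;
3. at some $t\in I$, $\ |E-\Psi_\Lambda(Y)|\le C\sigma^2$ and $\|d\Psi_\Lambda(Y)\|_*\le C\sigma$.

*Proof.* In a chart near $r_*$, the equations read

$$\dot r=h(r,u,v)+O(\beta),\qquad\dot v=M(u)^{-1}\big(f(r,u,v)-A(u)v-\mathcal E'(u)\big)+O(\beta),$$

where $h$ and $f$ are those of the isolated cluster.

Suppose assertion 1 fails. Then there are solutions on $I=[0,1]$ with $\eta_k\to0$ and $\sigma_k=o(n_k)$, where $n_k=\|\dot r_k\|_{L^2}$. By (5), both $\|v_k\|_{L^2\mathcal V}$ and $\sup\|u_k-u_k(0)\|_{\mathcal V}$ are $o(n_k)$. The functions $\chi_k=(r_k-r_k(0))/n_k$ are bounded in $H^1(I)$ and satisfy

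$$\dot\chi_k=c_k+h_r\chi_k+o(1)\ \text{ in }L^2,\qquad \dot v_k/n_k=c_k'+M(u_*)^{-1}f_r\chi_k+o(1)\ \text{ in }L^2\mathcal V^* .$$

Here $c_k,c_k'$ do not depend on time, and $h_r,f_r$ are the $r$-derivatives at $(r_*,u_*,0)$.

The first equation shows that $c_k$ is bounded and that a subsequence of $\chi_k$ converges strongly in $H^1$. Let $p$ be the derivative of the limit, so $\|p\|_{L^2}=1$. Differentiate both equations in the sense of distributions. Since $v_k/n_k\to0$, we obtain

$$\dot p=h_rp,\qquad f_rp=0 .$$

Thus $p$ solves the linearized rigid equations and leaves every load (12) unchanged. We show that $p=0$, writing $\delta$ for variations along $p$.

* Lemma 3 gives $\delta\Phi_{ij}=0$ and $\delta\mathsf L_i=0$ for every viscoelastic $i$. By the dipole term, the position of each $X_j$ in frame $i$ has zero variation.
* The symmetric part of $\delta\mathsf L_i=0$ reads
 $$\delta\Omega_i\otimes\Omega_i+\Omega_i\otimes\delta\Omega_i=2(\Omega_i\cdot\delta\Omega_i)I .$$
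 Taking the trace and using $\Omega_i\ne0$ gives $\delta\Omega_i=0$. Hence $\delta s_i=0$.
* We have $\frac d{dt}R_1^T(X_j-X_1)=R_1^T(V_j-V_1)-\Omega_1\times R_1^T(X_j-X_1)$. So the relative velocities have zero variation.
* Write $\delta(R_1^TR_j)=\hat\theta R_1^TR_j$. The linearized equation for the orientations gives $\dot\theta=\theta\times\Omega_1$. By Lemma 4, some vector $e=R_1^T(X_k-X_l)$ is not parallel to $\Omega_1$. The difference $X_k-X_l$ has zero variation in both frames $1$ and $j$, so $\theta=\lambda(t)e$. Then $\dot\lambda e=\lambda\,e\times\Omega_1$, which forces $\lambda=0$.

Hence $p=0$, a contradiction. This proves assertion 1.

For the other assertions, put $\mu(t)=|\dot r|+\|v\|_{\mathcal V}$, so that $\|\mu\|_{L^2(I)}\le C\sigma$. From the definitions,

$$\|\dot Y\|_{H^1}+|\dot\Omega^\circ|+|\Omega_1-\Omega^\circ|+|\Lambda-\mathbb I\Omega^\circ|\le C\mu .\tag{15}$$

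The velocity $\pi=\dot Y+\Omega_1\times Y$ satisfies

$$\tfrac d{dt}\langle\pi,\varphi\rangle+\langle\Omega_1\times\pi,\varphi\rangle+dU(Y)\varphi=O(\|v\|_{\mathcal V}+\beta)\|\varphi\|_{H^1}.$$

Integrate this against a fixed smooth bump function on $I$ of integral one. For any $t_0\in I$, (15) lets us replace $\pi,\Omega_1,Y$ by $\Omega^\circ(t_0)\times Y(t_0)$, $\Omega^\circ(t_0)$, $Y(t_0)$, with error $O(\sigma)$. Hence, throughout $I$,

$$\big\|dU(Y)+\langle\Omega^\circ\times(\Omega^\circ\times Y),\cdot\rangle\big\|_*\le C\sigma .$$

Testing with $\theta\times Y$ gives assertion 2. Choosing $t$ with $\mu(t)\le C\sigma$ and using (14) and (15) gives assertion 3. ∎

The next lemma is a gradient inequality of Łojasiewicz–Simon type [Ł, Si].

**Lemma 7.** There is $\alpha\in(0,1/5]$ with the following property. For $Y$ near $Y_*$ in $C^1$, and $\Lambda$ near $\Lambda_*$ with $|\Lambda|=|\Lambda_*|$,

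$$|\Psi_\Lambda(Y)-E_*|\le C\|d\Psi_\Lambda(Y)\|_*^{1+\alpha},\tag{16}$$

$$|\Psi_\Lambda(Y)-E_*|\le C\|d\Psi_\Lambda(Y)\|_*^2+C\big(\|Y-Y_*\|_{H^1}+|\Lambda-\Lambda_*|\big)^3 .\tag{17}$$

*Proof.* After a small rotation we may take $\Lambda=\Lambda_*$. Write $\Psi=\Psi(\chi,u)$, where $\chi$ is an analytic coordinate for positions and orientations, with $\chi=0$ at $Y_*$.

The angular velocity $\omega$ is that of a viscoelastic body, so $\omega=O(\varepsilon)$. Variations of $u$ do not move the centres $X_j$, so the $u$-derivatives of $\mathbb I$ are bounded independently of $d_S$. It follows that $\partial_u^2\Psi=H_0+O(\varepsilon)$. This holds as a form on $\mathcal V$ near $Y_*$, and as an operator $\mathcal W\to\mathcal Z$ at $Y_*$. For the latter, use the $L^4$ Calderón–Zygmund bound for the mutual fields.

The analytic implicit function theorem gives an analytic $\bar u(\chi)\in\mathcal W$ with $\partial_u\Psi(\chi,\bar u)=0$. Put $\psi(\chi)=\Psi(\chi,\bar u(\chi))$. Uniform convexity in $u$ gives $\|u-\bar u\|_{\mathcal V}\le C\|d\Psi\|_*$. Therefore

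$$|\Psi-\psi|\le C\|d\Psi\|_*^2,\qquad|\nabla\psi|\le C\|d\Psi\|_* .$$

Łojasiewicz's inequality $|\psi-\psi(0)|\le C|\nabla\psi|^{1+\alpha}$ for analytic functions now yields (16). For (17), use Taylor's formula and the bound $|\chi\cdot H\chi|\le C|H\chi|^2$ for the symmetric matrix $H=\psi''(0)$. ∎

## 5. Convergence

**Proposition 8.** In a non-colliding motion, a cluster locks if $d_S$ is bounded and $\varrho_S\ge ct^{2/3}$ for large $t$.

*Proof.* A single point mass is trivial, so let $S$ have a viscoelastic member. Expand the external field at the centre of mass:

$$b=\mathsf T(t)y+O(t^{-8/3}),\qquad\mathsf T=\mathsf T^T=O(t^{-2}),\qquad\dot{\mathsf T}=O(t^{-8/3}).$$

The last bound uses the boundedness of all velocities. In particular, $L(t)\to L_\infty$.

Suppose $L_\infty=0$. Then every limit in Lemma 4 has $\omega=0$, so $S$ is a single body. Its limiting shape is a critical point of $U$. This critical point is unique by strict convexity in $u$, so $S$ locks.

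Now assume $L_\infty\ne0$, so that every limit has $\omega\ne0$. By Lemma 4 and a subsequence argument, the conclusions of Lemma 6 hold on $[k,k+1]$ for all large $k$, with one constant and with $\beta=O(k^{-2})$. In particular, $\mu$ and $\Omega^\circ\times\mathbb I\Omega^\circ$ are square integrable at infinity.

*Step 1: tail estimates.* We have $\dot E=-D+\langle b,\dot y\rangle$ and

$$2\langle\mathsf Ty,\dot y\rangle=\tfrac d{dt}\langle\mathsf Ty,y\rangle-\langle\dot{\mathsf T}y,y\rangle .$$

Integration gives

$$E(t)-E_\infty=\int_t^\infty D+O(t^{-5/3}).\tag{18}$$

Put $\lambda=\Omega^\circ\cdot\mathbb I\Omega^\circ/|\Omega^\circ|^2$. It is bounded, and $\dot\lambda\in L^2(dt)$ by (15). Moreover $\Lambda-\lambda\Omega^\circ$ is square integrable in time, and hence so is $\|L\times y-\lambda\dot y\|_{L^2}$. Thus

$$\tfrac12\tfrac d{dt}|L|^2=\langle b,L\times y\rangle=\lambda\langle\mathsf Ty,\dot y\rangle+t^{-2}\phi(t)+O(t^{-8/3}),\qquad\phi\in L^2 .$$

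Integrating by parts as before and using Cauchy–Schwarz gives

$$|L(t)|-|L_\infty|=O(t^{-3/2}).\tag{19}$$

*Step 2: finite length.* We use Łojasiewicz's argument, adding a tail term as is customary for decaying perturbations [HT]. Put

$$\kappa_k=\int_k^\infty D+k^{-3/2},\qquad\sigma_k^2=\kappa_k-\kappa_{k+1}\ge\int_k^{k+1}D+ck^{-5/2}.$$

By Lemma 6, $\int_k^{k+1}\mu\le C\sigma_k$.

Fix one limit equilibrium. It has $E_*=E_\infty$ and $|\Lambda_*|=|L_\infty|$. Suppose $k$ is large and the reduced state at time $k$ lies in a small fixed neighbourhood of this equilibrium. At the time given by Lemma 6(3), rescale $\Lambda$ to length $|L_\infty|$. By (19), this changes $\Psi$ and $d\Psi$ by $O(k^{-3/2})$. Since $k^{-3/2}\le C\sigma_k^{6/5}$, estimates (16) and (18) give

$$\kappa_k\le C\sigma_k^{1+\alpha}+Ck^{-3/2}\le C\sigma_k^{1+\alpha}.$$

With $\gamma=\alpha/(1+\alpha)$, concavity gives

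$$\kappa_k^\gamma-\kappa_{k+1}^\gamma\ge\gamma\kappa_k^{\gamma-1}\sigma_k^2\ge c\,\sigma_k .$$

So, from time $k$ until it leaves the neighbourhood, the curve $(r,u)$ has length at most $C\kappa_k^\gamma$, with $u$ measured in $\mathcal V$. By (8), closeness in $\mathcal V$ implies closeness in $C^1$. Also $v\to0$ in $\mathcal V$.

Choose a large $k$ at which the state is very near the equilibrium. Since $\kappa_k\to0$, the curve never leaves the neighbourhood. It has finite length, so it converges to the equilibrium. ∎

**Proof of Theorem A.** Existence and uniqueness are Proposition 1. Suppose the motion neither collides nor disperses. Apply Lemma 5 and Proposition 8 to the whole system, for which $\varrho_S=\infty$. ∎

**Proof of Theorem C(1).** We obtain the asymptotic velocities by a convexity argument in the spirit of Graf and Dereziński; see [DG]. Let $x_i$ be one Cartesian coordinate of $X_i$. Fix $a\in\mathbb R$ and $\eta>0$. For each set $S$ of bodies, possibly empty, with total mass $m_S$, put

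$$\phi_S(t)=\sum_{i\in S}m_i(x_i-at)+\eta\,m_S^2\,t .$$

Suppose $S$ maximizes $\phi_S(t)$. Comparison with $S\setminus\{i\}$ and $S\cup\{j\}$ gives

$$x_i-x_j\ge\eta(m_i+m_j)t\qquad(i\in S,\ j\notin S).$$

Internal forces cancel, so $|\ddot\phi_S|\le C_\eta t^{-2}$ at such times when $t$ is large. Hence $\max_S\phi_S-2C_\eta\log t$ is convex for large $t$. It is $O(t)$ by (8), so $\max_S\phi_S/t$ converges.

Letting $\eta\to0$ shows that $\sum m_i(x_i/t-a)_+$ converges for every $a$. Thus all limit points of the vector $(x_i/t)_i$ define the same atomic measure with masses $m_i$. There are therefore finitely many limit points. The limit set is connected, so it is a single point.

A class $S$ with a common asymptotic velocity has $\varrho_S\ge ct$. If $d_S\not\to\infty$, Lemma 5 and Proposition 8 show that $S$ locks. ∎

**Proof of Theorem C(2).** By Theorem A we may assume that the motion disperses. Suppose that some pair, say $S=\{1,2\}$, has $\liminf d_S<\infty$. Let $\mathbf x$ be the vector from its centre of mass to $X_3$, and put $\varrho=|\mathbf x|$.

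On the intervals $I_k$ of Lemma 5, dispersal gives $\inf\varrho\to\infty$. There $L_S$ and $s_3$ are bounded, so conservation of angular momentum bounds $\mathbf x\times\dot{\mathbf x}$. Therefore

$$\ddot\varrho=\frac{|\mathbf x\times\dot{\mathbf x}|^2}{\varrho^3}-\frac{G(m_1+m_2+m_3)}{\varrho^2}+O(\varrho^{-3})\le-\frac c{\varrho^2}.$$

Since $\dot\varrho$ is bounded, $\int_{I_k}\varrho^{-2}\le C$. Hence $\int_{I_k}\varrho^{-3}\to0$, and $d_S$ is bounded by Lemma 5.

The differential inequality now holds for all large $t$. As $\varrho$ is concave and tends to infinity, $\dot\varrho>0$. Thus $\frac12\dot\varrho^2-c/\varrho$ is nonincreasing, and its limit is nonnegative. This gives $\varrho\ge c't^{2/3}$. By Proposition 8, the pair locks. ∎

## 6. Locking of three or more bodies is exceptional

For $z_*$ as in Lemma 2(b), let $\mathcal A$ be $\mathcal S(T)$ followed by the rotation $e^{-T\hat\omega}$ in each cluster. By (11), $\mathcal A$ is a finite-rank operator plus an operator of norm at most $1/3$. So its spectrum outside the closed unit disc consists of finitely many eigenvalues.

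**Lemma 9.** If some cluster has at least three bodies, then $\mathcal A$ has an eigenvalue of modulus greater than $1$.

*Proof.* The operator $\mathcal A$ is a direct sum over clusters, so we may consider this cluster alone. Let $\omega=|\omega|e_3$.

*Step 1: lowering the energy.* We use harmonicity of the interaction, as in Moeckel's theorem [M]. Identify the horizontal plane with $\mathbb C$, and let $Z_j$ be the horizontal position of $X_j$. Since there are at least three bodies, there are $a_j\in\mathbb C$, not all zero, with

$$\sum m_ja_j=0,\qquad\sum m_j\overline{Z_j}a_j=0 .$$

Consider four displacement fields $\zeta=(\zeta_j)$: the horizontal fields $a_j$ and $\mathrm ia_j$, and the vertical fields $(\operatorname{Re}a_j)e_3$ and $(\operatorname{Im}a_j)e_3$. Let $Y_\lambda$ be obtained by translating body $j$ by $\lambda\zeta_j$, and put

$$\phi_\zeta(\lambda)=U(Y_\lambda)+\frac{|L|^2}{2\,e_3\cdot\mathbb I(Y_\lambda)e_3}.$$

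Then $\phi_\zeta(0)=E_*$ and $\phi_\zeta'(0)=0$.

The interaction energy $U_{jk}$ of two disjoint bodies is harmonic in their relative translation. So the four second derivatives of $U$ add up to $\sum_{j<k}|a_j-a_k|^2\Delta U_{jk}=0$. The axial moment of inertia increases by $\lambda^2\sum m_j|a_j|^2$ for each horizontal field, and is unchanged for the vertical ones. Hence

$$\sum_\zeta\phi_\zeta''(0)=-2|\omega|^2\sum m_j|a_j|^2<0 .$$

Choose $\zeta$ with $\phi_\zeta''(0)<0$. Give $Y_\lambda$ a rigid rotation about $e_3$ with angular speed $|L|/|\mathbb I(Y_\lambda)e_3|$. Then rotate the whole state by an angle $O(\lambda)$ so that its angular momentum is exactly $L$. The resulting state is $O(\lambda)$ from $z_*(0)$, and its energy is at most $\phi_\zeta(\lambda)\le E_*-c\lambda^2$. Its elastic part $(u_*,0)$ is traction free, so Proposition 1 applies.

*Step 2: exponential growth.* Along this solution, the deficit $\Delta(t)=E_*-E(t)$ is nondecreasing. Fix $k$ and let $\lambda\to0$. By Lemma 2, the solution stays $O(\lambda)$ from $z_*$ on $[0,k+1]$. Lemma 6(3) with $\beta=0$, together with (17), gives

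$$\Delta(k)\le C_1\big(\Delta(k+1)-\Delta(k)\big)+O_k(|\lambda|^3),$$

where $C_1$ is independent of $k$. By induction,

$$\Delta(k)\ge c\,(1+1/C_1)^k\lambda^2-O_k(|\lambda|^3).$$

On the other hand, $E\ge\Psi_L(y)$ by (14), and $y_*(t)$ is a critical point of $\Psi_L$. Using Lemma 2(b),

$$\Delta(kT)\le C\|\delta(kT)\|^2\le C\|\mathcal A^k\|^2\lambda^2+o(\lambda^2),$$

with $C$ independent of $k$. Thus $\|\mathcal A^k\|^2\ge c(1+1/C_1)^{kT}$, and the spectral radius of $\mathcal A$ exceeds $1$. ∎

Linear instability does not by itself prove Theorem B. The semiflow is not invertible, so it might map a large set of data into a stable manifold. Estimate (11) rules this out.

**Proof of Theorem B.** Fix a partition into clusters and a collection $z_*$ of relative equilibria, at least one of which has three or more bodies. Let $P^u$ be the spectral projection of $\mathcal A$ for the eigenvalues of modulus greater than $1$.

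*Normalize* a state by a Galilean change in each cluster, giving the reference body of that cluster the position, velocity and orientation it has in $z_*(0)$. A single point mass needs no rotation. Let $\mathcal U_\eta$ be the closed set of states whose normalization is within $\eta$ of $z_*(0)$ and whose clusters are at least $1/\eta$ apart. The difference $z'-z$ of two solutions is always expressed in the frames that normalize $z$.

*Step 1. For every $\gamma>0$ there are $\eta,\kappa>0$ with the following property. If two solutions lie in $\mathcal U_\eta$ for all $t\ge t_0$, and $\|\delta(t_0)\|\le\kappa$, then*

$$\|P^u\delta(t_0)\|\le\gamma\|\delta(t_0)\| .\tag{20}$$

Put $\delta_k=\delta(t_0+kT)$. While $\|\delta_k\|\le\kappa$, Lemma 2(b) gives

$$\delta_{k+1}=\mathcal A\delta_k+o(1)\|\delta_k\|\qquad(\eta,\kappa\to0).$$

Choose an equivalent norm $\|\cdot\|'$ and numbers $\mu_1>\mu_2>1$ such that $\mathcal A$ expands by at least $\mu_1$ on $\operatorname{ran}P^u$ and has norm at most $\mu_2$ on $\ker P^u$.

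If (20) fails, then $\delta_0$ lies in a cone $\|P^u\delta\|'>\gamma'\|(I-P^u)\delta\|'$, with $\gamma'>0$ depending only on $\gamma$ and $z_*$. For small $\eta$ and $\kappa$, the recursion preserves this cone, and $\|P^u\delta_k\|'$ grows geometrically. So for some $k$,

$$\kappa<\|\delta_k\|\le C\kappa,\qquad\|P^u\delta_k\|\ge c_\gamma\kappa .$$

Let $\mathcal O$ be the orbit of $z_*(0)$ under independent Galilean changes of the clusters. Both solutions are within $C\eta$ of $\mathcal O$. Hence $\delta_k$ is within $C(\eta+\kappa^2)$ of the tangent space of $\mathcal O$ at $z_*(0)$.

Galilean images of $z_*$ are solutions of the decoupled equations, and they separate from $z_*$ at most linearly in time. So the powers of $\mathcal A$ grow at most linearly on this tangent space, and $P^u$ vanishes on it. We obtain $c_\gamma\kappa\le C(\eta+\kappa^2)$. This is false when $\eta=\kappa^2$ and $\kappa$ is small.

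*Step 2. There is $\gamma_0>0$ such that the graph of every linear map $\delta q\mapsto\delta w$ of norm at most $1$ contains a vector with $\|P^u\delta\|>\gamma_0\|\delta\|$.*

By Lemma 9 there is a nonzero complex functional $l=(l_q,l_w)$ with $l\mathcal A=\mu_0l$ and $|\mu_0|>1$. Applying (11) to vectors $(0,\delta w)$ gives

$$\|l_w\|\le\tfrac1{10}\|l_q\|+\tfrac13\|l_w\| ,$$

so $\|l_w\|\le\frac16\|l_q\|$. On the complexification of any such graph, $l$ therefore has norm at least $\frac56\|l_q\|>0$. Since $l=lP^u$, taking a real or imaginary part proves the claim.

*Step 3: measure zero.* Take $\eta$ from Step 1 with $\gamma=\gamma_0$. For $m\in\mathbb N$, let $\mathcal X_m\subset Q(w_0)$ be the set of data whose motion has no contact and lies in $\mathcal U_\eta$ for all $t\ge mT$.

The data with no contact up to time $mT$ form an open set. By Lemma 2(a), $\mathcal X_m$ is relatively closed in it, and the map $\Theta:q_0\mapsto z(mT)$ is locally Lipschitz on it. By Rademacher's theorem for Hilbert-valued maps, $\Theta$ is differentiable almost everywhere.

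Two data in $Q(w_0)$ have $\delta w(0)=0$. By (11), the cone $\|\delta w\|\le|\delta q|_\varepsilon$ is preserved from each time $kT$ to the next. Inside it, $|\delta q|_\varepsilon$ retains at least $9/10$ of its size at each step. So wherever $d\Theta$ exists, its $q$-component is invertible, and its image is a graph as in Step 2. Normalization preserves this property.

Suppose $\mathcal X_m$ has positive measure. Choose a density point $q_0\in\mathcal X_m$ at which $\Theta$ is differentiable. Every direction at $q_0$ is a limit of directions to points of $\mathcal X_m$. By Step 1, every vector in the image of $d\Theta(q_0)$ satisfies (20) with $\gamma=\gamma_0$. This contradicts Step 2.

So $\mathcal X_m$ has measure zero. Being relatively closed in an open set, it is also nowhere dense.

The space of normalized states is separable, and there are finitely many partitions. Hence countably many of the open $\eta(z_*)$-balls cover all the collections $z_*$ under consideration. A motion that splits into receding locked clusters, one of which has at least three bodies, eventually stays in one of the corresponding sets $\mathcal U_\eta$. Its datum therefore lies in a countable union of sets $\mathcal X_m$.

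This proves the general assertion. The case of a single cluster, together with Theorem A, gives the first assertion.

*Step 4: two bodies.* The implicit function theorem gives a critical point $u^0=O(G)$ of the sum of the elastic and self-gravitational energies. By convexity it minimizes this sum among the shapes allowed by (8). Call the minimum $e_0$.

Put $k_0=Gm_1m_2$, and let $\bar m$ be the reduced mass. Start with $w_0=(u^0,0)$ and $s=0$ on a circular Kepler orbit of large radius $d$. Then

$$E=e_0-\frac{k_0}{2d}+O(d^{-2}),\qquad|L|^2=\bar mk_0d .$$

The spins stay bounded by (8). So at any separation $\varrho\in[d/2,2d]$,

$$E\ge e_0+\frac{k_0d}{2\varrho^2}-\frac{k_0}\varrho-O(d^{-3/2}).$$

At $\varrho=d/2$ and at $\varrho=2d$, the right side is at least $e_0-3k_0/(8d)-O(d^{-3/2})$, which exceeds the initial energy. The separation therefore stays in $(d/2,2d)$, and the same holds for all nearby $q_0$. By Theorem A, these motions lock. ∎
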